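# The distribution of the 2-class groups of multiquadratic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ vary over the multiquadratic fields of given degree containing a fixed multiquadratic field. We determine the limiting distribution of the 2-Sylow subgroup of $[L:\mathbb Q]\cdot\mathrm{Cl}(L)$. For quadratic fields this is Smith's theorem, of which we give a new short proof. For the Dirichlet fields $\mathbb Q(i,\sqrt n)$ it completes the description of the 2-class group begun by Fouvry, Koymans and Pagano. The main step is to find the joint distribution of the 2-class groups of the fields $\mathbb Q(\sqrt{\pm dn})$ for any finite set of $d$.

## 1. Introduction

Write $C(F)$ for the 2-Sylow subgroup of the ordinary class group of $F$, and put $A(y)=2C(\mathbb Q(\sqrt y))$. Let $\eta_s=\prod_{j=1}^s(1-2^{-j})$. The Cohen–Lenstra measures on finite abelian 2-groups are
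$$P^-(A)=\frac{\eta_\infty}{|\mathrm{Aut}\,A|},\qquad P^+(A)=\frac{2\eta_\infty}{|A|\,|\mathrm{Aut}\,A|}.$$

### Previous results

Gerth [Ge] conjectured that $A(y)$ has law $P^-$ for $y<0$ and $P^+$ for $y>0$. Fouvry and Klüners [FK1] proved the prediction for the 4-rank, and Smith [Sm] proved the whole conjecture. Cyclic extensions of prime degree are treated in [KP, Sm]. For non-cyclic abelian fields, the known results concern the first few ranks.

- Fouvry, Koymans and Pagano [FKP] proved that $\mathbb Q(i,\sqrt n)$ has 4-rank $\omega_3(n)-1$ for almost all odd squarefree $n>0$. Here $\omega_j(n)$ counts prime factors congruent to $j$ modulo 4. They raised the problem of finding the right heuristics for this family. Koymans, Morgan and Smit [KMS] found the 4-rank of $K(\sqrt n)$ for every quadratic $K$.
- Fouvry and Klüners [FK2] found the joint law of the ranks of $A(n)$ and $A(-n)$.
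- Xu and Zhu [XZ] proved that, for fixed $d>1$, the ranks of $A(-n)$ and $A(-dn)$ are asymptotically independent. They conjectured that the groups are independent. When $\mathbb Q(\sqrt d)$ has odd class number, they showed that $4C(\mathbb Q(\sqrt d,\sqrt{-n}))\cong A(-n)\oplus A(-dn)$ for almost all $n$. This gave the law of the 8-rank, and they conjectured the law of the group.
- Liu [Li] proposed a Gerth-type conjecture for the isotypic quotients of class groups of abelian fields. For odd primes, Koymans and Liu [KL] computed the genus-type layers below the range of that conjecture.

### New results

Define a law $\nu$ on pairs $(A^-,A^+)$ as follows. Draw $A^-$ from $P^-$, and let $s$ be its rank. Put $t=s$ with probability $2^{-s}$, and $t=s-1$ otherwise. Then draw $A^+$ from $P^+$ conditioned on having rank $t$. The marginals of $\nu$ are $P^-$ and $P^+$.

**Theorem 1.** Fix a multiquadratic field $K$, possibly $\mathbb Q$, and $g\ge1$. Let $L$ run over the multiquadratic fields of a given signature with $L\supset K$ and $[L:K]=2^g$. Order them by discriminant or by the product of ramified primes. Let $k$ run over the quadratic subfields of $L$ not contained in $K$.

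1. For 100% of the fields $L$,
$$[L:\mathbb Q]\,C(L)\ \cong\ [K:\mathbb Q]\,C(K)\oplus\bigoplus_k 2C(k).$$
2. If $i\notin K$, the groups $2C(k)$ are asymptotically independent. They have law $P^-$ for imaginary $k$ and $P^+$ for real $k$.
3. If $i\in K$, the fields $k$ come in pairs $\mathbb Q(\sqrt{-y}),\mathbb Q(\sqrt y)$ with $y>0$. The pairs $(A(-y),A(y))$ are asymptotically independent, with law $\nu$.

The same holds for $L=K(\sqrt n)$, where $n$ runs over the squarefree integers of given sign coprime to a given integer, ordered by $|n|$.

**Theorem 2.** Let $d_1,\dots,d_r$ be distinct positive squarefree integers. Let $n$ run over the positive squarefree integers coprime to a given integer. Then the pairs $(A(-d_jn),A(d_jn))$ are asymptotically independent, with law $\nu$.

These theorems prove both conjectures of Xu and Zhu. They also show that reflection couples $A(n)$ and $A(-n)$ only through their ranks.

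**Corollary 3.** As $n>0$ runs over odd squarefree integers, $4C(\mathbb Q(i,\sqrt n))$ converges in law to $A^-\oplus A^+$, where $(A^-,A^+)$ has law $\nu$. The 8-rank equals $2s$ with density $2^{-s^2-s}\eta_\infty/\eta_s^2$. It equals $2s-1$ with density $2^{-s^2}\eta_\infty/(\eta_s\eta_{s-1})$.

Thus the 8-ranks $0,1,2$ each have density $\eta_\infty\approx0.2888$. By [FKP, Prop. 2.1 and Thm. 1.1], the 2-rank and 4-rank are almost always $2\omega_1(n)+\omega_3(n)-2$ and $\omega_3(n)-1$. So Corollary 3 completes the description of the 2-class group.

The next result is the case $\Gamma=(\mathbb Z/2)^g$, over $\mathbb Q$, of Liu's conjectured distribution.

**Corollary 4.** Let $L$ run over the totally real $\Gamma$-extensions of $\mathbb Q$, where $\Gamma=(\mathbb Z/2)^g$. For the nontrivial characters $\chi$ of $\Gamma$, the groups $2\bigl(C(L)\otimes_{\mathbb Z_2[\Gamma]}\mathbb Z_2(\chi)\bigr)$ are asymptotically independent, with law $P^+$.

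We give no rate of convergence. We also do not study the $2^j$-ranks of $L$ with $2^j\le[L:\mathbb Q]$.

### Method

We present $A(m)$ and $A(-m)$ by a single matrix of Fox derivatives over the ring $\mathbb Z_2\times_{\mathbb F_2}\mathbb Z_2$ (§3). Frobenius elements are lifted to a free pro-2 group once and for all. The entries are therefore values of fixed power series, whose coefficients are defined for every tuple of primes. We prove that these coefficients are quasirandom (§4). Together with an analysis modulo 2 (§5), this shows that the matrix behaves like a Haar random matrix (§6).

Describing class groups by Fox derivatives and Milnor invariants is an idea of Morishita [Mo]. Differencing over cubes of twists and then applying a bilinear estimate is Smith's idea [Sm]. The first case of Proposition 10 is close to the trilinear sieve of Koymans and Smith [KS]. The Cauchy–Schwarz argument for cylinder intersections goes back to [BNS]. We do not use the theorems of these works.

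## 2. The family and its Legendre symbols

Fix a finite set $\Sigma$ of primes containing 2, an integer $g\geq 1$, and $g$ signs. For odd $p$ put $p^*=\pm p\equiv1\pmod4$.

A *colour* is a nonzero vector in $\mathbb F_2^g$. A *coloured integer* is a squarefree $n>0$ prime to $\Sigma$, with a colour $c(p)$ for each $p\mid n$. Put $n_j=\prod_{c(p)_j=1}p^*$. Let $\Omega(N)$ be the set of coloured integers $n\le N$ for which $n_1,\dots,n_g$ have the chosen signs.

Put $\mathcal V=\{-1\}\cup\Sigma\cup\{p:p\mid n\}$. The numbers $-1,2,p^*$, indexed by $\mathcal V$, form a basis of a subgroup $\mathcal Q\cong\mathbb F_2^{\mathcal V}$ of $\mathbb Q^\times/\mathbb Q^{\times2}$. We identify a squarefree integer $a$ with its coordinate vector $(a_v)$.

Let $Y\subset\mathcal Q$ be generated by $-1$, $\Sigma$ and the $n_j$. Let $\mathcal Y$ consist of the integers $d\prod_{j\in J}n_j$, where $J\ne\emptyset$ and $d$ is a squarefree integer of either sign supported on $\Sigma$. Its index set $\{(d,J)\}$ does not depend on $n$. Put
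$$\mathcal M=\{m\in\mathcal Y:m_{-1}=0\}=\{m\in\mathcal Y:m\equiv1\ (4)\text{ or }m\equiv2\ (8)\}.$$
Then $\mathcal Y$ consists of the integers $m$ and $-m$ for $m\in\mathcal M$.

Write $c\in y$ if the primes of colour $c$ divide $y$. Any two elements of $\mathcal Y$ contain a common colour.

**Theorem 5.** For $n$ uniform in $\Omega(N)$ and $N\to\infty$, the pairs $(A(-|m|),A(|m|))$, $m\in\mathcal M$, converge in law to independent pairs with law $\nu$.

This implies Theorem 2 and parts 2 and 3 of Theorem 1. Indeed, let $\Sigma$ contain the primes ramified in $K$. Every $g$-tuple of rational square classes is uniquely of the form $(d_jn_j)_j$, with the $d_j$ supported on $\Sigma$. Every $L$ equals $K(\sqrt{d_1n_1},\dots,\sqrt{d_gn_g})$ for the same number of tuples. For fixed $d_j$, each of our orderings is by a constant times a power of $n$. So each family is a finite union of families $\Omega(N)$, apart from the negligible set where some colour is missing.

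### Boxes

Put $\mathcal L=\log\log N$. Cut $(\exp\mathcal L^3,\infty)$ into consecutive intervals $(x,x+x/\log N]$. By the prime number theorem, such an interval below $N$ contains at least $2x/(\log N)^3$ primes.

An interval, and each prime in it, is *large* if $x\ge\exp\mathcal L^{10}$. A large interval is *low* if $\log x\le(\log N)^{1/3}$ and *high* if $\log x\ge(\log N)^{2/3}$. Elements of $\mathcal V$ that are not large are *small*.

A *box* is a set of coloured integers obtained as follows. Fix the product $n_0$ of the prime factors up to $\exp\mathcal L^3$. Let the other prime factors range independently over given distinct intervals. Fix all colours. Within a box we regard $\mathcal V$ as a fixed index set.

By Page's theorem, at most one real primitive character of conductor at most $\exp\mathcal L^5$ has a real zero exceeding $1-c_0\mathcal L^{-5}$, for a suitable absolute $c_0>0$. If it exists, its conductor $q_N$ tends to infinity with $N$. Call a box *good* if:

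- all its elements are at most $N$;
- $n$ has at most $2^{g+1}\mathcal L$ prime factors, of which at most $\sqrt{\mathcal L}$ are small;
- each colour has at least $\mathcal L/4$ low primes and $\mathcal L/4$ high primes;
- $q_N\nmid 8n_0\prod_{p\in\Sigma}p$.

**Lemma 6.** Good boxes are disjoint and cover a proportion $1-o(1)$ of the coloured integers $n\le N$.

*Proof.* Disjointness is clear. There are asymptotically $CN(\log N)^{2^g-2}$ coloured integers up to $N$. For nonnegative multiplicative $f$ supported on squarefree integers and bounded on primes, [HT, Thm. 01] gives
$$\sum_{n\le N}f(n)\ll\frac N{\log N}\prod_{p\le N}\Bigl(1+\frac{f(p)}p\Bigr).$$
Let $\omega$ count the prime factors of a given colour in a set $E$ of primes up to $N$. For fixed $z>0$ it follows that $\mathbb E z^\omega\ll\exp\bigl((z-1)\sum_{p\in E}1/p\bigr)$. Markov's inequality now gives the second and third conditions. The first then holds when $n\le N(1+1/\log N)^{-2^{g+1}\mathcal L}$.

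The probability that $a\mid n$ is $O(2^{g\omega(a)}/a)$. This gives the last condition. It also shows that two prime factors share an interval with probability $o(1)$. ∎

### The random model

For an odd prime $p\in\mathcal V$ and $v\in\mathcal V\setminus\{p\}$, let $Z_{pv}\in\mathbb F_2$ be the additive Legendre symbol modulo $p$ of the basis element indexed by $v$. Put
$$Z_{pp}=0,\qquad e_p=Z_{p,-1},\qquad f_p=Z_{p,2},\qquad z_p(w)=\sum_vZ_{pv}w_v .$$
Quadratic reciprocity reads
$$Z_{pq}+Z_{qp}=e_pe_q\qquad(p\ne q\text{ odd}).\tag{1}$$
The *corner* of $Z$ consists of the entries with both indices small. In the *model*, the corner is fixed, and $Z$ is otherwise uniform subject to (1) and the sign conditions. The sign conditions prescribe $\sum_{p\mid n_j}e_p$ for each $j$.

**Lemma 7.** On the part of a good box lying in $\Omega(N)$, the law of $Z$ is within $o(1)$ in total variation of a mixture of models.

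*Proof.* First ignore the signs. Use as coordinates the $Z_{pv}$ with $v<p$. There are $\exp O(\mathcal L^2)$ characters in these coordinates. It suffices to show that each one involving a large prime $p$ has average $O(\exp(-\mathcal L^3/4))$ over the box.

Suppose the character involves the symbol between $p$ and another varying prime $q$. Fix the remaining primes and apply [FK1, Lemma 15]:
$$\sum_{p\le P,\ q\le Q}\alpha_p\beta_q\Bigl(\frac pq\Bigr)\ll PQ\,(P^{-1/3}+Q^{-1/3})\qquad(|\alpha_p|,|\beta_q|\le1).$$

Otherwise the dependence on $p$ is through a nonprincipal real character modulo $8n_0\prod_{q\in\Sigma}q=\exp O(\mathcal L^4)$. This character is not the exceptional one. By [MV, Thm. 11.16], its sum over the primes up to $x\ge\exp\mathcal L^{10}$ is $O(x\exp(-c_1\mathcal L^5))$ for some $c_1>0$.

Finally, the sign conditions have probability $2^{-g}+o(1)$, so we may condition on them. ∎

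## 3. Class groups from Fox derivatives

Let $G$ be the Galois group of the maximal pro-2 extension of $\mathbb Q$ unramified outside $\infty$ and the primes up to $N$. Let $\kappa:G\to\mathbb Z_2^\times$ be the cyclotomic character, and $\chi_a$ the character of $\mathbb Q(\sqrt a)$. Choose the following elements of $G$:

- for odd $p\le N$, an inertia generator $\tau_p$ and a Frobenius $\sigma_p$ at one prime over $p$, with $\chi_{p^*}(\sigma_p)=1$;
- elements $\tau_{-1},\tau_2$ of an inertia group at 2, with $\kappa(\tau_{-1})=-1$ and $\kappa(\tau_2)=5$;
- a complex conjugation $\sigma_\infty$.

The $\tau_v$ are dual to the basis $-1,2,p^*$ of $H^1(G,\mathbb F_2)$. So the free pro-2 group $F$ on the $\tau_v$ surjects onto $G$. Fix arbitrary lifts of $\sigma_p$ and $\sigma_\infty$ to $F$, denoted by the same letters. **These choices do not depend on $n$.**

**Lemma 8** (see [Ko, Ch. 11]). The kernel of $F\to G$ is normally generated by $r_\infty=\sigma_\infty^2$ and the elements $r_p=\sigma_p\tau_p\sigma_p^{-1}\tau_p^{-p}$ for odd $p\le N$.

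*Proof.* Let $G'$ be the group with this presentation. The surjection $G'\to G$ is an isomorphism on $H^1(-,\mathbb F_2)$. The group $H^2(G,\mathbb F_2)$ injects into $\mathrm{Br}(\mathbb Q)$, and a Brauer class is determined by its invariants away from 2. The local pro-2 Galois groups at those places map to $G$ through $G'$. Hence $H^2(G,\mathbb F_2)\to H^2(G',\mathbb F_2)$ is injective. The five-term sequence gives $G'=G$. ∎

Let $F$ act on $\mathbb Z_2[[(T_v)_v]]$ by $\tau_v\mapsto1+T_v$. The Fox derivative $\partial_v$ is the continuous crossed homomorphism from $F$ to this ring with $\partial_v\tau_v=1$ and $\partial_v\tau_{v'}=0$ for $v'\ne v$. For a character $\rho$, write $(\partial_v\sigma)(\rho)$ for the value at $T_{v'}=\rho(\tau_{v'})-1$.

Put $D(\rho)=(\mathbb Q_2/\mathbb Z_2)(\rho)$. A cocycle $\phi:F\to D(\rho)$ can take arbitrary values on the generators, and
$$\phi(\sigma)=\sum_v(\partial_v\sigma)(\rho)\,\phi(\tau_v).$$

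Define
$$R=\{(a_0,a_1)\in\mathbb Z_2^2:a_0\equiv a_1\bmod 2\},\quad \varepsilon=(0,2),\quad \bar R=R/2R=\mathbb F_2[\varepsilon]/(\varepsilon^2).$$
For $m\in\mathcal M$ let $\rho=(\rho_0,\rho_1)=(\chi_m,\kappa\chi_{-m}):G\to R^\times$. At $\rho$, the variable $T_p$ for odd $p$ equals $-2$ if $p\mid m$ and $0$ otherwise. Also $T_{-1}=0$, and $T_2$ equals $(0,4)$ or $(-2,-6)$. All these values lie in $2R$.

Let $p_m$ be the largest prime factor of $m$. Put $\delta_m=1$ if $m>0$ and $\delta_m=0$ otherwise. We define a matrix $M_m$ over $R$.

- Its rows are the odd primes $p\mid m$, together with $\infty$ if $m>0$.
- Its columns are $-1$, $2$ and the odd primes $p\mid m$ other than $p_m$.
- Its *marked column* $*$ is $2$ if $m$ is odd and $-1$ if $m$ is even.

The entries are
$$(M_m)_{pv}=(\partial_v\sigma_p)(\rho)-\mathbf 1_{v=p}\frac{1-\rho(\sigma_p)}2,\qquad (M_m)_{\infty v}=(\partial_v\sigma_\infty)(\rho).$$
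If $m$ has $r$ odd prime factors, the size is $(r+\delta_m)\times(r+1)$. A matrix *presents* the module with its columns as generators and its rows as relations.

**Proposition 9.** Suppose $m$ has a prime factor congruent to 3 modulo 4. Write $M_m=(M_0,M_1)$, with $M_0,M_1$ over $\mathbb Z_2$.

1. $A(m)$ is isomorphic to the group presented by $M_0$ with the marked column deleted.
2. $A(-m)$ is isomorphic to the torsion subgroup of the group presented by $M_1$.

*Proof.* Let $k=\mathbb Q(\sqrt{\pm m})$, with character $\chi$. Let $\mathrm{Sel}(k)\subset H^1(\mathbb Q,D(\chi))$ consist of the classes that are trivial at $\infty$ and at the primes ramified in $k$, and unramified elsewhere.

Restriction to $k$ is injective on $H^1(-,D(\chi))$, both globally and locally, because $D(\chi)$ is 2-divisible. Every unramified character of $k$ of 2-power order is a restriction, because the Hilbert class field is generalized dihedral over $\mathbb Q$. Since $-1$ is not a norm from $k$, Hilbert 90 shows that the ramified primes generate $C(k)[2]$. Hence
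$$\mathrm{Sel}(k)\cong\bigl(C(k)/C(k)[2]\bigr)^\vee=2\,C(k)^\vee .\tag{2}$$

Let $S=\{\infty\}\cup\{p:p\mid 2m\}$. Let $H_j\subset H^1(G_{\mathbb Q,S},D(\rho_j))$ consist of the classes that are trivial at all places of $S$ other than 2. We claim that $H_j$ is the kernel of $M_j$ on vectors over $\mathbb Q_2/\mathbb Z_2$.

Each class has a unique cocycle with $\phi(\tau_{p_m})=0$. For odd $p\nmid m$, being unramified means $\phi(\tau_p)=0$. For odd $p\mid m$, being a coboundary on $\langle\sigma_p,\tau_p\rangle$ means $\phi(\sigma_p)=\frac{1-\rho_j(\sigma_p)}2\phi(\tau_p)$. At $\infty$ the condition is $\phi(\sigma_\infty)=0$ if $m>0$, and is empty if $m<0$. A cocycle on $F$ satisfying these conditions kills all the relators. So the claim follows from Lemma 8.

*Part 1.* Take $k=\mathbb Q(\sqrt m)$. We must show that $\phi\in H_0$ lies in $\mathrm{Sel}(k)$ exactly when $\phi(\tau_*)=0$. This is necessary, because $\tau_*$ is an inertia element fixing $k$.

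Conversely, suppose $\phi(\tau_*)=0$. View $\phi|_k$ as an idele class character $\psi$, with component $\psi_2$ on $k_2^\times=(k\otimes\mathbb Q_2)^\times$. Then $\psi_2$ kills:

- $\mathbb Q_2^\times$, since $\phi(\sigma^2)=0$ whenever $\chi(\sigma)=-1$, so that $\psi$ kills the transfer;
- $\sqrt m$, since every other local component of $\psi$ does;
- a unit of norm $\kappa(\tau_*)^{\pm1}$, corresponding to $\tau_*$ under local reciprocity.

Put $\mathcal U=k_2^\times$ if 2 does not split, and $\mathcal U=\mathbb Q_2^\times\cdot(\mathbb Z_2^\times\times\mathbb Z_2^\times)$ if it does. By Hilbert 90, the norm identifies $\mathcal U/\mathbb Q_2^\times\mathcal U^2$ with a subgroup of order 4 in $\mathbb Q_2^\times/\mathbb Q_2^{\times2}$. The norms $-m$ and $\kappa(\tau_*)$ are independent there. Since $\psi_2$ has 2-power order, it kills $\mathcal U$. This is the required condition at 2.

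*Part 2.* Take $k=\mathbb Q(\sqrt{-m})$, in which 2 ramifies. Put $T=\mathbb Z_2(\rho_1)$, whose Cartier dual is $D(\chi_{-m})$. The connecting map
$$H^1(G_{\mathbb Q,S},D(\rho_1))\to H^2(G_{\mathbb Q,S},T)_{\rm tors}$$
is onto and has divisible kernel. Its local version is injective at each $v\in S\setminus\{2\}$, because $H^1(\mathbb Q_v,T\otimes\mathbb Q_2)=0$. So $H_1$ modulo its divisible part is the group of torsion classes in $H^2(G_{\mathbb Q,S},T)$ that vanish on $S\setminus\{2\}$.

Such a class also vanishes at 2. This follows from the Poitou–Tate sequence, since the global and 2-adic invariants of $D(\chi_{-m})$ are the same group $\mathbb Z/2$. By Poitou–Tate duality [NSW, §8.6], the locally trivial classes in $H^2(G_{\mathbb Q,S},T)$ form the dual of $\mathrm{Sel}(k)$. Now use (2). ∎

### Reduction modulo 2

Let $\bar M_m$ be the reduction of $M_m$ over $\bar R$. The constant term of $\partial_v\sigma_p$ is $Z_{pv}$ modulo 2, and $\rho(\sigma_p)=\chi_m(\sigma_p)\cdot(1,p^*)$. Extend a vector $w$ on the columns by zero to $\mathcal V$. With sums over odd primes dividing $m$, we obtain
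$$\begin{aligned}(\bar M_mw)_p&=z_p(w)+(z_p(m)+\varepsilon f_p)w_p\\&=e_pw_{-1}+f_pw_2+(m_2+\varepsilon)f_pw_p+\sum_{q\ne p}Z_{pq}(w_p+w_q),\\(\bar M_mw)_\infty&=w_{-1}+\sum_pe_pw_p.\end{aligned}\tag{3}$$
Thus $\bar M_m$ depends only on $Z$. Use (1) and the fact that $\sum_pe_p=1+\delta_m$. The sum of all the entries of $\bar M_mw$ is then
$$w_{-1}+w_2\sum_pf_p+(m_2+\varepsilon)\sum_pf_pw_p .\tag{4}$$

## 4. The Fox coefficients are quasirandom

A subset of a product of sets is a *cylinder intersection* if it is defined by conditions each of which omits at least one variable.

Fix $h\ge1$. Let $X$ be the set of tuples of primes $x=(p,q,t_1,\dots,t_h)$, where $p$ ranges over a high interval below $N$ and $q,t_1,\dots,t_h$ range over distinct low intervals. Let $\mu(x)\in\mathbb F_2$ be the coefficient of $T_{t_1}\cdots T_{t_h}$ in $\partial_q\sigma_p$, reduced modulo 2.

**Proposition 10.** If $N$ is large in terms of $h$, then every cylinder intersection $\mathcal C\subset X$ satisfies
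$$\Bigl|\sum_{x\in\mathcal C}(-1)^{\mu(x)}\Bigr|\le|X|\exp(-\mathcal L^9).$$

*Proof.* **Step 1: differencing.** Split $\mathcal C$ into $4^h$ cylinder intersections on which all the symbols $(t_j^*/p)$ and $(t_j^*/q)$ are constant. The indicator of one piece can be written
$$b'(t,p)\,b''(t,q)\prod_jb_j(x).$$
Here all factors are indicators, $b_j$ omits $t_j$, and $b',b''$ include the conditions on the symbols.

For a real function $\Phi$, applying Cauchy–Schwarz once in each variable gives
$$\Bigl|\mathbb E_t\,\Phi(t)\prod_jb_j\Bigr|^{2^h}\le\mathbb E_{t^0,t^1}\prod_{\omega\in\{0,1\}^h}\Phi(t^\omega),\qquad t^\omega=(t_1^{\omega_1},\dots,t_h^{\omega_h}).$$
Apply this for each $(p,q)$ with $\Phi=(-1)^\mu b'b''$, and use Hölder's inequality in $(p,q)$. Tuples with some $t_j^0=t_j^1$ contribute $O(\exp(-\mathcal L^{10}/2))$. It therefore suffices to fix any other $t^0,t^1$ and prove
$$\mathbb E_{p,q}\ \alpha_p\beta_q(-1)^{\sum_\omega\mu(p,q,t^\omega)}\ll\exp(-\mathcal L^{10}/4).\tag{5}$$
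Here $|\alpha_p|,|\beta_q|\le1$, and both sequences are supported on primes that split completely in
$$E=\mathbb Q\Bigl(\sqrt{(t_j^0)^*(t_j^1)^*}:1\le j\le h\Bigr).$$

**Step 2: Hecke characters.** Let $\Gamma=\mathrm{Gal}(E/\mathbb Q)$, with standard generators $\gamma_j$. Specialize $T_{t_j^0}$ and $T_{t_j^1}$ to $s_j=\gamma_j-1\in\mathbb F_2[\Gamma]$, and all other variables to 0. This turns $\partial_q$ into a cocycle $\phi_q:F\to\mathbb F_2[\Gamma]$.

We have $s_j^2=0$. Let $\ell:\mathbb F_2[\Gamma]\to\mathbb F_2$ extract the coefficient of $s_1\cdots s_h$. In the group basis, this is the coefficient of $\gamma_1\cdots\gamma_h$. Then
$$\sum_\omega\mu(p,q,t^\omega)=\ell(\phi_q(\sigma_p)).$$

Consider the homomorphism $F\to\mathbb F_2[\Gamma]\rtimes\Gamma$ defined by $\phi_q$. For odd $l$ other than $q$ and the $t_j^a$, it kills $\tau_l$ and hence $r_l$. It also kills $r_q$. Indeed $q$ splits in $E$, so $\sigma_q$ and $\tau_q$ both map into the elementary abelian group $\mathbb F_2[\Gamma]$.

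Only $2h+1$ relators remain. Divide the split primes $q$ into $O_h(1)$ classes according to the values of $\phi_q$ on these relators. If $q,q'$ lie in the same class, then $\phi_q-\phi_{q'}$ descends to $G$ by Lemma 8. Hence
$$\psi_{q,q'}=(-1)^{\ell\circ(\phi_q-\phi_{q'})}$$
is a Galois character of $E$ of order at most 2, unramified outside $2qq'\prod t_j^a$ and $\infty$.

This character is nontrivial when $q\neq q'$: it takes the value $-1$ on the conjugate of $\tau_q$ by a lift of $\gamma_1\cdots\gamma_h$.

Fix one class and an element $q_0$ of it, and put $\psi_q=\psi_{q,q_0}$. For split $p$, the element $\sigma_p$ is a Frobenius at a prime $\mathfrak p$ of $E$ of norm $p$, and $\mathfrak p$ does not depend on $q$. Absorbing $(-1)^{\ell(\phi_{q_0}(\sigma_p))}$ into $\alpha_p$, we are left with $\sum_{p,q}\alpha_p\beta_q\psi_q(\mathfrak p)$.

**Step 3: the bilinear estimate.** Let $X_p,X_q$ be the ranges of $p,q$, and put $P=\max X_p$. Extend $\psi_q$ by zero to ideals not prime to $2qq_0\prod t_j^a$. By Cauchy–Schwarz, the square of our sum is
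$$\ll|X_p|\sum_{q,q'}\Bigl|\sum_{\mathfrak a\subset\mathcal O_E}\psi_q(\mathfrak a)\psi_{q'}(\mathfrak a)e^{-N\mathfrak a/P}\Bigr|.$$
For $q=q'$ the inner sum is $O_h(P(\log P)^{2^h})$, by comparison with a divisor function.

For $q\ne q'$ the character is nonprincipal. The norm of its modulus and the discriminant of $E$ are at most $\exp O_h((\log N)^{1/3})$. Write the sum as a Mellin integral and move to the line $\mathrm{Re}\,s=1/2$. The convexity bound for Hecke $L$-functions [IK, Ch. 5] shows that the sum is at most $P^{1/2}\exp O_h((\log N)^{1/3})$, which is $O(P^{2/3})$.

Since $|X_p|\ge P/(\log N)^3$, the square of the average in (5) is
$$\ll(\log N)^{O_h(1)}\bigl(|X_q|^{-1}+P^{-1/3}\bigr)\ll\exp(-\mathcal L^{10}/2).\qquad∎$$

## 5. The matrices modulo 2

In this section $Z$ is drawn from the model. All estimates are uniform in the good box and the corner.

### Solutions take all possible values

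Fix finite $\bar R$-modules $B^y$ for $y\in\mathcal Y$. Put $B=\bigoplus_yB^y$. For a colour $c$ put $B_c=\bigoplus_{y\ni c}B^y$, with projection $\pi_c:B\to B_c$.

We consider vectors $w=(w_v)\in B^{\mathcal V}$ with $w_p\in B_{c(p)}$ for all large $p$. Each linear form $\lambda:B\to\mathbb F_2$ gives an element $\lambda(w)\in\mathcal Q$. For large $p$, consider the equations
$$z_p(w^y)=(z_p(y)+\varepsilon f_p)\,w_p^y\qquad\text{for all }y\in\mathcal Y\text{ divisible by }p.\tag{$E_p$}$$

Call $w$ *nondegenerate* if, for every $y$ and every nonzero $\lambda$ factoring through $B^y/\varepsilon B^y$, the vector $\lambda(w)$ is neither zero nor $y$.

Call $w$ *rich* if, for every colour $c$ and every $t\in B_c$, we have $w_p=t$ for at least $\sqrt{\mathcal L}$ low primes and $\sqrt{\mathcal L}$ high primes of colour $c$.

**Lemma 11.** Fix $B$ and $s$. The expected number of nondegenerate, non-rich $w$ satisfying $(E_p)$ at all but at most $s$ large primes is $o(1)$.

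*Proof.* Drop the sign conditions, at the cost of a factor $2^g$. Let $\mathcal Q_0$ be spanned by $Y$ and the small basis vectors. Given $w$, define
$$\mathcal A=\{\lambda:\lambda(w)\in\mathcal Q_0\},\qquad H=\mathcal A^\perp\subset B,$$
$$X=Y+\{\lambda(w):\lambda\in B^*\},\qquad X_0=Y+\{\lambda(w):\lambda\in\mathcal A\}.$$
Choose a set $P_0$ of $O(1)$ large primes, containing the exceptional ones, such that the coordinates at $P_0$ and at the small indices span $X^*$.

For a fixed $w$, the restrictions $z_p|_X$, for large $p\notin P_0$, are independent and uniform. To see this, condition on the $e_p$ and on the symbols among these primes. The $Z_{pv}$, for $v\ne-1$ small or in $P_0$, remain independent and uniform. The corresponding coordinates span the forms on $X$ that kill the class of $-1$. On that class, $z_p$ takes the uniform value $e_p$.

Now fix $\mathcal A$, the map $\mathcal A\to\mathcal Q_0$, the set $P_0$, and the $w_v$ for $v$ small or in $P_0$. There are $\exp O(\sqrt{\mathcal L})$ choices.

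Consider a remaining prime $p$ of colour $c$. The value $t=w_p$ lies in a prescribed coset of $H$, which depends only on $c$. The form $\zeta=z_p|_{X_0}$ is uniform. Given $\zeta$, the value $z=z_p(w)$ is uniform on the coset of $H$ defined by
$$\lambda(z)=\zeta(\lambda(w))\qquad(\lambda\in\mathcal A).$$
Let $\Theta_\zeta$ act on $B^y$ by $\zeta(y)+\varepsilon\zeta(2)$. The expected number of solutions with the fixed data is at most $\prod_p\theta_{c(p)}$, where
$$\theta_c=\mathbb E_\zeta\,\frac1{|H|}\#\{(t,z)\text{ in these cosets}:t\in B_c,\ \pi_cz=\Theta_\zeta t\}.$$
The set being counted is empty or a translate of the corresponding subgroup of $H^2$. Its size is therefore at most
$$|H\cap B_c|\cdot|H\cap\ker\pi_c|\le|H|.$$
So $\theta_c\le1$.

*Case $\mathcal A=0$.* Each $t\in B_c$ contributes exactly $1/|B_c|$ to $\theta_c$. The contribution of non-rich $w$ is thus bounded by the probability that independent uniform values $w_p$ fail to be rich. This is exponentially small in $\mathcal L$.

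*Case $\mathcal A\ne0$.* Suppose that $\theta_c=1$ for every $c$. Equality above forces $H$ to be stable under $\pi_c$, and $H\cap B_c$ to be stable under every $\Theta_\zeta$. The operator $\Theta_\zeta^2$ acts on $B^y$ by $\zeta(y)$, and these scalars separate the elements $y$. Also $\Theta_\zeta+\Theta_\zeta^2=\varepsilon\zeta(2)$. Hence $H$ is a direct sum of submodules of the $B^y$.

It follows that $\mathcal A$ contains a nonzero $\lambda$ factoring through some $B^y/\varepsilon B^y$. Choose $c\in y$. Since there is a solution $(t,z)$ for every $\zeta$, we have
$$\zeta(\lambda(w))=\lambda(z)=\zeta(y)\lambda(t)\qquad\text{for all }\zeta\in X_0^*.$$
The value $\lambda(t)$ is prescribed independently of $\zeta$. So $\lambda(w)$ is zero or $y$, contradicting nondegeneracy.

Thus some $\theta_c$ is less than 1. It has bounded denominator, so the product is again exponentially small in $\mathcal L$. In both cases this absorbs the $\exp O(\sqrt{\mathcal L})$ choices. ∎

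### Moments

A *pointed module* is a module with a chosen element, which homomorphisms must preserve. Let $Q_m$ be the module presented by $\bar M_m$, pointed by the marked generator. Regard $Q=\bigoplus_mQ_m$ as a pointed module over $\bar R^{\mathcal M}$.

**Proposition 12.** For every finite pointed module $B=\bigoplus_{m\in\mathcal M}B^m$,
$$\mathbb E\,\#\mathrm{Sur}(Q,B)\longrightarrow\prod_m|B^m|^{-\delta_m}.$$

*Proof.* Put $B^y=0$ for $y\notin\mathcal M$. Consider the vectors $w$ for which $w^m$ is supported on the columns of $M_m$ and has the prescribed marked coordinate. Homomorphisms $Q\to B$ are those with $\bar M_mw^m=0$ for all $m$.

A surjection is nondegenerate, because $w^m_{p_m}=0$. So by Lemma 11, the non-rich surjections contribute $o(1)$. Rich vectors generate $B$, and they form a proportion $1-o(1)$ of all vectors. The matrix $M_m$ has $\delta_m$ more rows than unmarked columns. It therefore suffices to prove the following.

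*Claim.* Fix a rich $w$, but let the coordinates $w^m_{-1}$ for odd $m$ be uniformly random. Then $(\bar M_mw^m)_m$ is uniformly distributed.

Take linear forms $u_v^m$ on $B^m$, one for each row $v$ of $M_m$. Suppose that the random bit
$$\Phi=\sum_{m,v}\langle u^m_v,(\bar M_mw^m)_v\rangle$$
is biased. We must show that $u=0$. In Steps 1 and 2 we fix a value of $w_{-1}$ for which $\Phi$ is biased.

*Step 1.* Let $p$ be large and $q\ne p$ odd. Flipping both $Z_{pq}$ and $Z_{qp}$ preserves the model. By (3), it changes $\Phi$ by a constant, which must vanish:
$$\sum_{m:\ pq\mid m}\langle u_p^m+u_q^m,\ w_p^m+w_q^m\rangle=0.\tag{6}$$
Restrict to the large primes of one colour $c$. The $w_p$ take every value in $B_c$. Let $u_c$ be the value of $u_p$ at one prime with $w_p=0$. Then (6) gives
$$\langle u_p+u_c,w_p\rangle=0,\qquad\langle u_p+u_c,w_q\rangle=\langle u_q+u_c,w_p\rangle.$$
So $u_p=u_c+b(w_p,\cdot)$ for an alternating form $b$ on $B_c$.

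*Step 2.* Let $t,t'\in B_c$ be distinct and nonzero. Choose a set $I$ of four large primes of colour $c$ on which $w$ takes the values $0,t,t',t+t'$. For odd $p\ne q$, make the substitution
$$e_p\mapsto e_p+\mathbf 1_{p\in I},\qquad Z_{pq}\mapsto Z_{pq}+e_p\mathbf 1_{q\in I}+\mathbf 1_{p,q\in I,\ p<q}.$$
This bijection preserves (1), the corner and the signs. Since $\sum_Iw_p=0$ and $\sum_Iu_p=0$, formula (3) shows that it changes $\Phi$ by
$$\sum_{p<q\text{ in }I}\langle u_p,w_p+w_q\rangle=\sum_{p<q\text{ in }I}b(w_p,w_q)=b(t,t').$$
Hence $b=0$.

Now fix any odd $q$ in (6), and let $p$ vary over the large primes of colour $c$. We find $u_q^m=u_c^m$ whenever $q\mid m$ and $c\in m$. So $u_q^m=u^m$ is independent of the odd prime $q\mid m$.

*Step 3.* Put $\tilde u^m=u^m+u^m_\infty$ if $m>0$, and $\tilde u^m=0$ otherwise. By (4),
$$\Phi=\sum_m\Bigl\langle u^m,\ w^m_{-1}+\sum_{p}f_p\bigl(w_2^m+(m_2+\varepsilon)w_p^m\bigr)\Bigr\rangle+\sum_m\Bigl\langle\tilde u^m,\ w^m_{-1}+\sum_{p}e_pw_p^m\Bigr\rangle,$$
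where $p$ runs over the odd primes dividing $m$. This is an affine function of $e$, $f$ and $w_{-1}$.

Since $\Phi$ is biased, the coefficient of $e_p$ for large $p$ can depend only on the colour of $p$. Richness gives $\tilde u^m=0$. The coefficient of $f_p$ must vanish for large $p$, so $u^m\circ(m_2+\varepsilon)=0$. For even $m$ this gives $u^m=0$. For odd $m$, the random coordinate $w_{-1}^m$ forces $u^m=0$. ∎

The following lemma is an instance of the method of Sawin and Wood [SW].

**Lemma 13.** Let $Q_N$ be random finite pointed $\bar R^{\mathcal M}$-modules. Suppose that $\mathbb E\,\#\mathrm{Sur}(Q_N,B)\to a_B\le1$ for every finite pointed $B$. Then $Q_N$ converges in law, and the limit depends only on the numbers $a_B$.

*Proof.* For each $B$, the number of unpointed homomorphisms $Q_N\to B$ has bounded mean. This gives tightness. Applying the same bound to $B\oplus B$ gives uniform integrability. So every subsequential limit $Q$ has moments $a_B$.

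Möbius inversion in the lattice of submodules gives
$$|\mathrm{Aut}\,B|\cdot\mathbf 1_{Q\cong B}=\sum_{\pi:Q\twoheadrightarrow B}\ \sum_{Q'\subset\ker\pi}\text{Möb}(Q',\ker\pi).$$
A term vanishes unless $\ker\pi/Q'$ is semisimple. If it has multiplicities $j=(j_m)$, the term equals $\prod_m(-1)^{j_m}2^{j_m(j_m-1)/2}$.

A pair $(\pi,Q')$, together with an identification of this quotient, amounts to a pointed extension $B'$ of $B$ and a surjection $Q\to B'$, up to equivalence. For given $j$ there are at most $C_B^{\sum j_m}$ classes of such extensions. The expected number of pairs is therefore determined by the moments. It is at most $C_B^{\sum j_m}/\prod_m|\mathrm{GL}_{j_m}(\mathbb F_2)|$.

The resulting series for $\Pr(Q\cong B)$ converges absolutely, so it determines the law. ∎

Independent uniform $(r+\delta_m)\times(r+1)$ matrices over $\bar R$, each with one marked column, have the moments of Proposition 12 as $r\to\infty$. We conclude:

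**Corollary 14.** The tuple $(Q_m)_m$ has the same limiting law as the tuple of pointed modules presented by these independent uniform matrices.

## 6. Proof of Theorem 5

By Lemmas 6 and 7, we may work in one good box and use the conclusions of §5 with probability $1-o(1)$. Also with probability $1-o(1)$, every $m$ has a prime factor congruent to 3 modulo 4.

### Schur complements

Delete the marked column of $\bar M_m$ and reduce modulo $\varepsilon$. Let $s_m$ be the dimension of the right kernel of this matrix. Choose a maximal invertible submatrix, by a rule depending only on $Z$. By Corollary 14 the $s_m$ are bounded in probability, so we may fix them.

Write $M_m$ in blocks, with $M_{11}$ corresponding to the chosen submatrix, and put
$$U^m=\begin{pmatrix}-M_{21}M_{11}^{-1}&1\end{pmatrix},\qquad W^m=\begin{pmatrix}-M_{11}^{-1}M_{12}\\1\end{pmatrix},\qquad S^m=U^mM_mW^m.$$
The Schur complement $S^m$ has size $(s_m+\delta_m)\times(s_m+1)$. It presents the same pointed $R$-module as $M_m$. For $h\ge1$, replacing $M_m$ by $M_m+2^hE$ changes $S^m$ by
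$$2^h\sum_{p,q}E_{pq}\,U^m_pW^m_q\pmod{2^{h+1}R}.\tag{7}$$
Here $U_p^m$ is a column of $U^m$ and $W_q^m$ is a row of $W^m$. Only their reductions over $\bar R$ matter. From now on $U$ and $W$ denote these reductions, which depend only on $Z$.

### The vectors $U$ and $W$ are jointly rich

Take $B^m=\bar R^{s_m+1}$ and $B^{-m}=\bar R^{s_m+\delta_m}$. Put $w^m=W^m$, extended by zero. Define $w^{-m}$ by
$$w_p^{-m}=U_p^m\quad(p\mid m\text{ odd}),\qquad w^{-m}_{-1}=U^m_\infty+\sum_pe_pU_p^m,$$
with all other coordinates zero. Here $U_\infty^m=0$ if $m<0$.

By (1) and (3), the entry of $U^m\bar M_m$ in an odd prime column $q$ is
$$z_q(w^{-m})+(z_q(m)+e_q+\varepsilon f_q)\,w_q^{-m},$$
and $z_q(m)+e_q=z_q(-m)$. Thus $w$ satisfies $(E_p)$ at all but boundedly many large primes.

We check nondegeneracy. For $\lambda\neq0$ on $B^m/\varepsilon B^m$, the vector $\lambda(W^m)$ is nonzero and vanishes at $p_m$. So it is neither zero nor $m$.

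For $\lambda\neq0$ on $B^{-m}/\varepsilon B^{-m}$, the vector $\lambda(U^m)$ is nonzero and kills all unmarked columns modulo $\varepsilon$. If $\lambda(w^{-m})$ were the class of $-m$, then $m$ would be odd and $\lambda(U^m)$ would be the all-ones vector. By (4), that vector does not kill the unmarked column $-1$.

So by Lemma 11, $w$ is rich with probability $1-o(1)$.

### Equidistribution of the Schur complements

Fix a value of $Z$ for which $w$ is rich. Let $\Lambda$ be a fixed continuous character of the additive group of tuples $(S^m)_m$. Assume that $\Lambda$ is nontrivial on the multiples of 2. We claim that
$$\Bigl|\sum_{n\in\text{box},\ Z(n)=Z}\Lambda\bigl((S^m)_m\bigr)\Bigr|\le|\text{box}|\exp(-\mathcal L^8).\tag{8}$$

Let $h\ge1$ be maximal such that $\Lambda$ is nontrivial on the multiples of $2^h$. Products of a column and a row span the matrices. So there are $m_0\in\mathcal M$, a column $a\in B^{-m_0}$ and a row $b\in B^{m_0}$ with $\Lambda(2^hab)=-1$.

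Choose a colour $c\in m_0$. By richness, we can choose $h+2$ distinct *special* indices of colour $c$:

- a high index $p$ with $U_p^{m_0}=a$ and all other components of $w_p$ zero;
- a low index $q$ with $W_q^{m_0}=b$ and all other components of $w_q$ zero;
- low indices $t_1,\dots,t_h$ at which $w$ vanishes.

Fix all other primes, and let $x=(p,q,t_1,\dots,t_h)$ vary. The matrices $M_m$ with $c\notin m$ do not depend on $x$.

For $c\in m$, expand each Fox derivative in $M_m$. Group its monomials according to the set $J$ of special primes whose variables occur in them. The group indexed by $J$ takes a value in $2^{|J|}R$. So modulo $2^{h+1}R$, only the groups with $|J|\le h$ matter.

Such a group depends only on the primes in $J$ and on those indexing the row and the column. It therefore omits one of the $h+2$ variables, with one exception. The exception occurs when the row and column are distinct special indices $i,j$, and $J$ consists of the other $h$. That group equals $2^h\mu_{ij}(x)$ modulo $2^{h+1}R$. Here $\mu_{ij}(x)$ is the coefficient of $\prod_{l\in J}T_l$ in $\partial_j\sigma_i$, and it is the same for every $m$.

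Partition the tuples $x$ according to the following data:

- the values modulo $2^{h+1}R$ of all the non-exceptional groups;
- all the symbols $Z_{lv}$;
- the residues of the special primes modulo $2^{h+3}$.

The last two items determine the terms $(1-\rho(\sigma_l))/2$ modulo $2^{h+1}R$. We have listed $O(\mathcal L^2)$ functions, each taking boundedly many values. Each omits a variable, since $h+2\ge3$. So we obtain $\exp O(\mathcal L^2)$ cylinder intersections.

On each of them, $M_m$ is congruent modulo $2^{h+1}R$ to a constant matrix plus $2^h(\mu_{ij}(x))_{i\ne j}$. Consider one on which the symbols equal $Z$. By (7) and the choice of the special indices, only the entry $(p,q)$ of $M_{m_0}$ contributes. Thus
$$\Lambda\bigl((S^m)_m\bigr)=\text{constant}\cdot(-1)^{\mu(x)}.$$
Proposition 10 now gives (8).

There are only $\exp O(\mathcal L^2)$ values of $Z$, so we may sum (8) over them. By Fourier inversion, modulo any fixed power of 2 and up to $o(1)$ in total variation, **the $S^m$ are, given $Z$, independent Haar random lifts of their reductions over $\bar R$.**

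### Identifying the law

Take a matrix over $\bar R$ with a marked column, and consider the pointed $R$-module presented by a Haar random lift. Its law is unchanged by row operations, by changes of generators fixing the marked generator, and by adding an identity block.

These operations connect any two presentations of the same pointed module that have the same excess of rows over columns. Indeed, adjoin the generators of each presentation to the other, so that the row spaces agree. Over a local ring, two generating tuples of a module that have equal length differ by an invertible matrix.

Together with Corollary 14, this shows that the pointed modules presented by the $M_m$ have the same limiting law, modulo each power of 2, as those presented by independent Haar random $(r+\delta_m)\times(r+1)$ matrices over $R$. In the Haar model, the probability that an elementary divisor of either matrix in Proposition 9 is divisible by $2^j$ tends to 0 as $j\to\infty$, uniformly in $r$. So the groups in Proposition 9 also have the same limiting law.

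A Haar random matrix over $R$ is a pair of independent Haar lifts to $\mathbb Z_2$ of one uniform matrix over $\mathbb F_2$. In Proposition 9, the imaginary field corresponds to a square matrix. The real field corresponds to a matrix with one column more if $m<0$, and one column fewer if $m>0$.

The torsion of the cokernel of a Haar random $r\times r$ matrix over $\mathbb Z_2$ has limiting law $P^-$. For an $r\times(r+1)$ matrix or its transpose, the limiting law is $P^+$ [Wo]. Given the reduction, our two groups are independent, and the law of each depends only on its rank.

Suppose the square matrix has corank $s$ over $\mathbb F_2$. An added column lies in its column space with probability $2^{-s}$. Its kernel lies in a given coordinate hyperplane with probability tending to $2^{-s}$. So in both cases the second group has rank $s$ with limiting probability $2^{-s}$, and rank $s-1$ otherwise. The law is $\nu$. ∎

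## 7. The class group of the compositum

It remains to prove Theorem 1(1) and the corollaries. Let $L=K(\sqrt{d_1n_1},\dots,\sqrt{d_gn_g})$, with $n$ in a good box.

For $y\in\mathcal Y$, let $V_y$ be the group of $a\in\mathcal Q$ that have even valuation at all large $p\nmid y$ and lie in $\{1,y\}\mathbb Q_p^{\times2}$ for all large $p\mid y$.

**Lemma 15.** The following holds with probability $1-o(1)$. Let $a_y\in V_y$ for $y\in\mathcal Y$, and let $\gamma\in K^\times$ have even valuation above every large prime. If $\gamma\prod_ya_y$ is a square in $L$, then $a_y\in\{1,y\}$ for all $y$. If $\gamma$ itself is a square in $L$, then it is a square in $K$.

*Proof.* By Kummer theory, $\gamma\prod a_y$ is a square in $K$ times a product of some of the $d_jn_j$. So for large $p$, the parity of the valuation of $\prod a_y$ at $p$ depends only on the colour of $p$.

Take $B^y=\mathbb F_2$ and $w^y=a_y$ when $a_y\notin\{1,y\}$, and $B^y=0$ otherwise. This $w$ is nondegenerate and satisfies every $(E_p)$. By Lemma 11, we may assume that all such vectors are rich. If some $B^y\ne0$, richness shows that the parity is not constant on a colour $c\in y$. This proves the first assertion.

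The second holds because every nonempty product of the $d_jn_j$ has odd valuation at some large prime. ∎

Assume the conclusion of Lemma 15, and that each $y\in\mathcal Y$ has a prime factor congruent to 3 modulo 4. Let $k=\mathbb Q(\sqrt y)$ run over the quadratic subfields of $L$ not contained in $K$.

**(a) The norm map $C(L)\to C(K)\oplus\bigoplus_kC(k)/C(k)[2]$ is surjective.**

It suffices to show that the dual map is injective on 2-torsion. By (2), a 2-torsion element of the dual is given by an unramified extension $K(\sqrt\gamma)/K$ and by elements $a_y\in V_y$. It maps to zero exactly when $\gamma\prod a_y$ is a square in $L$. In that case Lemma 15 shows that all its components vanish.

**(b) The units of $K$ and of the fields $k$ generate a subgroup of odd index in $\mathcal O_L^\times$.**

Decomposing 1 into idempotents in $\mathbb Q[\mathrm{Gal}(L/\mathbb Q)]$ gives
$$[L:\mathbb Q]=[K:\mathbb Q]\,N_{L/K}+\sum_k\bigl(2N_{L/k}-N_{L/\mathbb Q}\bigr).\tag{9}$$
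So the index is finite.

For real $k$, the fundamental unit $u_k>1$ has norm 1. Put
$$\beta_k=N_{k/\mathbb Q}(1+u_k)=(1+u_k)^2/u_k .$$
This rational number is a norm from $k$ and generates the square of an ideal of $k$. Hence $\beta_k\in V_{-y}$. It is positive and is not a square in $k$, so $\beta_k\notin\{1,-y\}$.

Suppose that $u\prod u_k^{j_k}$ is a square in $L$, with $u\in\mathcal O_K^\times$. Lemma 15 shows that all $j_k$ are even, and then that $u$ is a square in $K$. Thus the index is odd.

**(c) Extension of ideals $\iota:C(K)\oplus\bigoplus_k2C(k)\to C(L)$ is injective.**

Take a 2-torsion element of the kernel. Represent it by an ideal $\mathfrak c$ of $K$ with $\mathfrak c^2=(\gamma)$, and by products $\mathfrak b_k$ of ramified primes of $k$.

The class of $\mathfrak b_k$ is a square. So we can write $\mathfrak b_k^2=(b_k)$, where $b_k\in\mathbb Z$ is a norm from $k$. Thus $b_k\in V_{-y}$.

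Since $\mathfrak c\prod\mathfrak b_k$ is principal in $L$, the number $\gamma\prod b_k$ is a unit times a square in $L$. By (b),
$$\gamma u\prod_kb_k\beta_k^{j_k}\in L^{\times2}$$
for some $u\in\mathcal O_K^\times$ and $j_k\in\{0,1\}$. The factor $\beta_k^{j_k}$ is omitted for imaginary $k$.

Lemma 15 gives $b_k\beta_k^{j_k}\in\{1,-y\}$ modulo squares. So $b_k$ is a unit times a square in $k$, and $\mathfrak b_k$ is principal.

We may therefore repeat the argument with all $b_k=1$. Then all $j_k=0$, and $\gamma u$ is a square in $K$. So $\mathfrak c$ is principal as well.

**Proof of Theorem 1(1).** The norm $N_{L/\mathbb Q}$ kills $C(L)$. By (9) and (a),
$$[L:\mathbb Q]\,C(L)=\iota\Bigl([K:\mathbb Q]\,C(K)\oplus\bigoplus_k2C(k)\Bigr).$$
Now apply (c). ∎

**Proof of Corollary 3.** Take $K=\mathbb Q(i)$ in Theorem 1. Under $P^-$, rank $s$ has probability $2^{-s^2}\eta_\infty/\eta_s^2$. The 8-rank is $s+t$, with $t$ as in the definition of $\nu$. ∎

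**Proof of Corollary 4.** Take $K=\mathbb Q$, and let $k$ be the field of $\chi$. The dual of $C(L)\otimes_{\mathbb Z_2[\Gamma]}\mathbb Z_2(\chi)$ is the group $\Psi$ of unramified $\Gamma$-invariant classes in $H^1(L,D(\chi))$. By (2) and (a), restriction embeds $\mathrm{Sel}(k)$ in $2\Psi$. By Theorem 5, it suffices to show that this embedding is onto.

We use the fact that 2 kills the cohomology of an abelian group when one of its elements acts as $-1$. Let $\psi\in\Psi$. Its transgression in $H^2(\Gamma,D(\chi))$ is then the image of a quadratic form $\mathsf q\in H^2(\Gamma,\mathbb F_2)$.

Every nontrivial $t\in\Gamma$ generates an inertia group, because all colours occur. Since $\psi$ is unramified, its transgression vanishes on $\langle t\rangle$. For $t\notin\ker\chi$ this means $\mathsf q(t)=0$. Writing $\chi$ additively, we get $\mathsf q=a(a+\chi)$ for a linear form $a$. Such a class lies in the image of the connecting map for multiplication by 2 on $D(\chi)$. So the transgression vanishes, and $\psi$ is the restriction of some $\phi\in H^1(\mathbb Q,D(\chi))$.

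At each prime $p$, the class $\phi$ is inflated from $\mathrm{Gal}(L\mathbb Q_p^{\rm ur}/\mathbb Q_p)$. This group is abelian, and its inertia subgroup is killed by 2. So $2\phi$ is locally trivial if $p$ does not split in $k$, and is unramified if $p$ splits. It is also trivial at $\infty$. Hence $2\phi\in\mathrm{Sel}(k)$. ∎
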